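# Bose-Einstein condensation of interacting bosons on inhomogeneous arrays in every dimension larger than one

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Bose-Hubbard ground state condenses into a single one-particle state on every array of bounded coordination whose volume grows with an exponent $d>1$, provided the filling is large enough. The repulsion is held fixed in the thermodynamic limit, and no symmetry or external potential is required. We then consider combs with a backbone of constant coordination and dimension $d>1$, and with fingers of arbitrary length. At any density per backbone site, the topology-induced condensate localized on the backbone survives a weak, size-independent repulsion, and its fraction tends to one with the coupling going to zero.

---

The possibility of building quantum systems on lattices of almost any shape has made geometry a control parameter for Bose-Einstein condensation (BEC). Burioni *et al.* [1] discovered that geometry alone can produce BEC below two dimensions: free bosons on a comb collect in states localized on the backbone. The effect was traced to a hidden part of the spectrum [2], and free bosons on such graphs have since been analyzed in detail [3,4].

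Josephson arrays, however, have a charging energy. For interacting bosons on low-dimensional inhomogeneous structures there are mean-field and renormalization-group treatments of the comb [5,6], and Gutzwiller calculations on fractals [7]. Harmonic theory predicts ground-state order when the spectral dimension exceeds one [8,9], whereas a recent variational study of hard-core bosons on Sierpiński gaskets finds only quasi-long-range order [10]. The main proofs of BEC at fixed repulsion concern periodic or homogeneous systems. Reflection positivity handles hard-core bosons at half filling on hypercubic lattices with $d\ge2$ [11,12], and recent preprints of OpenAI treat the dilute gas in three-dimensional space [13].

Here we shall prove that interacting bosons condense at zero temperature in every dimension $d>1$, and that the spatial condensation of Ref. [1] withstands a fixed repulsion once the backbone has $d>1$. To our knowledge, these are the first proofs of BEC below two dimensions for a short-range model at fixed interaction. As in Refs. [13,14], we estimate the second moment of a likelihood ratio. Those works average over random paths, while our estimate comes from the variational principle.

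Let $\Lambda$ be a finite connected graph with adjacency matrix $A$. We study the Bose-Hubbard model with on-site repulsion,
$$H=-t\sum_{x,y}A_{xy}a_x^\dagger a_y+\frac U2\sum_x n_x(n_x-1),\qquad t,U>0. \tag{1}$$
We say that a sequence of graphs of diverging size has *dimension at least $d$* if its coordination numbers lie between fixed bounds $z_-$ and $z_+$ and, for a fixed $\gamma>0$ and all sites $x$,
$$\#\{y:\operatorname{dist}(x,y)\le r\}\ge\gamma r^d\qquad(0<r\le\text{diameter}). \tag{2}$$
Throughout, $d>1$ and $I=1+(1+\gamma^{-1/2})^2(d+1)/(d-1)$.

The Sierpiński gasket has $d=\ln3/\ln2$, and two gaskets glued at their corners have constant coordination four. Another family is obtained by repeatedly replacing each link with a path of $k\ge2$ links carrying one tooth at an interior site. These iterated combs are trees with $d=\ln(k+1)/\ln k$, arbitrarily close to one. Attaching bounded decorations gives them constant coordination three. Square and cubic lattices also satisfy (2).

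Our first result holds for any such geometry.

**(A)** *Let the arrays $\Lambda$ have dimension at least $d>1$. Fix $t,U,\rho>0$ and put $\Delta=t(z_+-z_-)/U$. In the ground state with $N=\lfloor\rho|\Lambda|\rfloor$ particles, the occupation $N_0$ of the uniform one-particle state obeys*
$$\liminf_{|\Lambda|\to\infty}\frac{N_0}{|\Lambda|}\ \ge\ \rho-1-\Delta-2I\sqrt{\frac Ut(\rho+\Delta+3)}. \tag{3}$$

Thus there is BEC for every $U/t$ at large filling. The depleted fraction is $O(\sqrt{U/t\rho})$ as $\rho\to\infty$, the order predicted by Bogoliubov theory.

For the second result, take a backbone $\Gamma$ of constant coordination $z\ge3$. Attach to each $x\in\Gamma$ a finger $\{(x,y):|y|\le L\}$, with $(x,0)$ identified with $x$. The one-particle ground state of this comb is $w_y/\sqrt{|\Gamma|}$. It is uniform along the backbone and, as shown below, $w_y\le2^{-|y|}$.

**(B)** *Let the backbones $\Gamma$ have dimension at least $d>1$, and let $L\ge0$ depend on $\Gamma$ in any way. Fix $t,\rho>0$. In the ground state with $N=\lfloor\rho|\Gamma|\rfloor$ particles, the occupation $N_0$ of the one-particle ground state obeys*
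$$\lim_{U\to0}\ \liminf_{|\Gamma|\to\infty}\frac{N_0}{N}=1. \tag{4}$$

The thermodynamic limit is taken first, so BEC occurs at every sufficiently small fixed $U$. If $L\to\infty$, the condensate occupies a vanishing fraction of the array. If $L=0$, we obtain BEC at every filling on $\Gamma$ itself.

We first collect some facts about the energy and the spectrum. We then derive a general criterion for BEC and apply it to (A) and (B).

On functions of $N$ labelled positions, $H$ is $-t$ times the sum over moves of one particle along one link, plus the potential $W=U\sum_{i<j}\delta_{x_ix_j}$. By the Perron-Frobenius theorem, its normalized ground state $\psi$ is unique, positive and symmetric. Trial functions therefore need not be symmetrized. Let $E_N$ be the ground-state energy, and put $m=N+1$ and $\mu=E_{N+1}-E_N$.

We need the fact that *$E_N$ is convex in $N$, even if an on-site potential is added to (1)*. The proof uses standard Lee-Yang methods [15,16]. Represent states by polynomials, with $a_x^\dagger=\zeta_x$ and $a_x=\partial/\partial\zeta_x$. Call a polynomial stable if it does not vanish when all $\operatorname{Im}\zeta_x>0$. By Hurwitz's theorem, nonzero limits of stable polynomials of bounded degree are stable.

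Imaginary-time evolution with the one-body matrix $h$ maps $P(\zeta)$ to $P(e^{-\beta h}\zeta)$. It preserves stability because $e^{-\beta h}$ is invertible with nonnegative entries. The operator $1+n_x/r$ with $r>0$ also preserves stability, since $\operatorname{Im}(r/\zeta_x+\partial_xP/P)<0$. So do the dilations $e^{cn_x}$ with real $c$. Taking $r^2=k/\beta U$, so does
$$\lim_{k\to\infty}\left[(1+n_x/r)e^{-n_x/r}\right]^k=e^{-\beta Un_x^2/2}.$$
By the Trotter formula, $e^{-\beta H}(1+\sum_x\zeta_x)^R$ is stable for every integer $R\geq 1$. Setting all variables equal gives a polynomial with only real zeros. Its positive coefficients $\binom RN(1,e^{-\beta H}1)_N$ are log-concave in $N$ by Newton's inequalities. Taking logarithms, dividing by $-\beta$ and letting $\beta\to\infty$ proves convexity.

In particular, $\psi$ minimizes $H-\mu\sum_xn_x$ over all particle numbers. This gives a local density bound, in the spirit of Ref. [17]. Fix a site $x$, and let $\Phi$ be a ground state, over all particle numbers, of $H'=H-\mu\sum_yn_y-2Un_x$. Put $s_y=\|a_y\Phi\|$. Minimality gives $(\Phi,a_y^\dagger[H',a_y]\Phi)\ge0$. The Schwarz inequality and $(\Phi,n_y^2\Phi)\ge s_y^4$ then give
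$$Us_y^3\le t(As)_y+(\mu+3U)s_y\qquad\text{for all }y. \tag{5}$$
Let $p_x$ be any upper bound for $s_x^2$ over all nonnegative solutions of (5). Since $H'\ge(\Phi,H'\Phi)\ge E_N-\mu N-2Up_x$, we have on $N$-boson states
$$H-E_N\ge2U(n_x-p_x). \tag{6}$$

Now let $w$, with $0<w_x\le1$, be a candidate for the condensate wave function, and put $Z=\sum_xw_x^2$. The chemical potential satisfies
$$\frac{E_m^{(2U)}}{m}\le\mu\le\frac{-t(w,Aw)+UN}{Z}, \tag{7}$$
where $E^{(2U)}_m$ is the ground-state energy with doubled repulsion. The upper bound comes from the trial function $\psi\otimes w$. For the lower bound, write the $m$-particle Hamiltonian as that of the particles other than $i$, which is at least $E_N$, plus the terms involving $i$. Then average over $i$ in the ground state.

To $w$ we associate the matrix $K=\operatorname{diag}\big((Aw)_x/w_x\big)-A$. For any real function $h$ on the sites,
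$$(wh,K\,wh)=\sum_{\text{links }xy}w_xw_y(h_x-h_y)^2. \tag{8}$$
Hence $K\ge0$, with kernel spanned by $w$. Let $\lambda_1\le\lambda_2\le\dots$ be its positive eigenvalues and $u_j$ the orthonormal eigenvectors. The dimension will enter only through the conditions
$$\sum_j\frac{u_j(x)^2}{\sqrt{\lambda_j}}\le J\ \text{ for all }x,\qquad Z\sqrt{\lambda_1}\to\infty, \tag{9}$$
with $J$ independent of the size.

For $w=1$, $K$ is the graph Laplacian, and (2) implies (9) with $J=I$ by a standard argument (compare Ref. [18]). Let $h$ be a normalized combination of the $u_j$ with $\lambda_j\le\lambda$. By (8), $h_x$ differs by at most $\sqrt{r\lambda}$ from the average of $h$ over the ball of radius $r$ around $x$. That average is at most $(\gamma r^d)^{-1/2}$ in modulus, and it vanishes if $r$ exceeds the diameter. Choosing $r=\lambda^{-1/(d+1)}$, we find
$$\sum_{\lambda_j\le\lambda}u_j(x)^2\le\min\left\{1,\ (1+\gamma^{-1/2})^2\lambda^{d/(d+1)}\right\}.$$
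Integration against $\frac12\lambda^{-3/2}d\lambda$ gives the first condition in (9). Summation over $x$ at $\lambda=\lambda_1$ gives $|\Lambda|\sqrt{\lambda_1}\ge\text{const}\,|\Lambda|^{(d-1)/2d}$, which is the second.

We now derive the criterion. Fix $t$ and $U$, and consider a sequence of arrays with $\|K\|$ bounded and (9) satisfied. Assume also that, for a fixed $p>0$ and all $x$,
$$p_x\le p,\qquad \mu+t(Aw)_x/w_x\ge0. \tag{10}$$
Set
$$g=4Up/t,\qquad \epsilon=(Z\sqrt{\lambda_1})^{-1/2},\qquad\kappa=t\epsilon\sqrt{\lambda_1}.$$
Then $\epsilon\to0$, $\kappa\to0$ and $\kappa Z=t/\epsilon\to\infty$. The symbol $o(1)$ will refer to this thermodynamic limit.

The idea is to construct one $m$-particle state $D$ that has a large overlap with $a_x^\dagger\psi$ for every $x$. For $X=(x_1,\dots,x_m)$, let $\psi_i(X)$ be $\psi$ evaluated with $x_i$ omitted. With the probability distribution $\pi_x=w_x^2/Z$, define
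$$S=\Big(\frac1m\sum_i\pi_{x_i}\psi_i^2\Big)^{1/2},\qquad D=\frac{\kappa}{H-E_m+\kappa}\,S. \tag{11}$$
The function $D$ is positive and symmetric, and $\|D\|\le\|S\|=1$. Write $\langle F\rangle=\sum_XD(X)^2F(X)$. For a probability distribution $f$ on $\Lambda$, put
$$\phi_i=\frac{\psi_i}{D},\qquad G_f=\frac1m\sum_if_{x_i}\phi_i^2,$$
and write $G_x$ when $f=\delta_x$. Thus $G_f$ is the likelihood ratio, relative to $D^2$, of the ground state with one extra particle placed according to $f$. Indeed, for symmetric $F$,
$$\langle G_xF\rangle=\sum_{Y\in\Lambda^N}\psi(Y)^2F(x,Y). \tag{12}$$
In particular $\langle G_f\rangle=1$. With $\sigma=S/D=G_\pi^{1/2}$, the definition of $D$ reads
$$HD/D=E_m-\kappa(1-\sigma). \tag{13}$$

Introduce the $N$-particle functions $\eta_x(Y)=\psi(Y)^2/D(x,Y)$ and the numbers
$$b_x=\frac{\|\eta_x\|^2}{m},\qquad c_x=\frac{(\eta_x,n_x\eta_x)}{m},\qquad b=\max_xw_x^2b_x,\qquad C=\langle G_\pi^2\rangle .$$
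By (12), $\langle G_x^2\rangle=b_x+c_x$. The criterion consists of three inequalities:
$$t\sum_yA_{xy}\sqrt{b_x/b_y}\ \le\ U\min\{c_x/b_x,\ p_x\}-\mu+\kappa, \tag{14}$$
$$b_x+c_x\ \le\ C+\frac{b}{w_x^2}\,(1+J\sqrt g)+o(1)(b+C), \tag{15}$$
$$\liminf N_0/Z\ \ge\ \liminf C/b. \tag{16}$$
Here $N_0$ is the occupation of $w/\sqrt Z$, and (15) holds uniformly on sites where $w_x$ exceeds any fixed positive number. Inequality (14) bounds $c_x$ from below and (15) bounds it from above. Together they will force $C/b$ to be large.

To prove them, fix labels $i,j$, possibly equal, and freeze $x_i$ and $x_j$. We use
$$\chi=\psi_i\psi_j/D=\phi_i\phi_jD$$
as a trial function for the remaining particles. There are $N-1$ of these if $i\ne j$, and $N$ if $i=j$, in which case $\chi=\eta_{x_i}$.

For a move $X\to X'$, denote values at $X'$ by primes. Put $\xi_i=\phi_i'/\phi_i-1$ if the moving particle is not $i$, and $\xi_i=-1$ if it is. With $W_i$ the interaction energy without particle $i$, the eigenvalue equation for $\psi$ becomes
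$$E_N=W_i-t\sum_{X'}\frac{D'}D(1+\xi_i),$$
where the sum runs over the moves of all $m$ particles. The kinetic part of $H\chi/\chi$ is likewise $-t\sum_{X'}(D'/D)(1+\xi_i)(1+\xi_j)$. Subtracting the eigenvalue equations for $i$ and $j$ and adding (13), we obtain the identity
$$\frac{H\chi}{\chi}=2E_N-E_{N+1}+\kappa(1-\sigma)+V_{ij}-t\sum_{X'}\frac{D'}D\,\xi_i\xi_j. \tag{17}$$
Here $V_{ij}=U\delta_{x_ix_j}$ for $i\ne j$, and $V_{ii}=U(n_{x_i}(X)-1)$.

Multiply (17) by $\chi^2$ and sum over the unfrozen positions. For $i\ne j$, the variational principle and the convexity bound $E_{N-1}\ge2E_N-E_{N+1}$ give
$$t\sum\chi^2\sum_{X'}\frac{D'}D\xi_i\xi_j\le\sum\chi^2\left[U\delta_{x_ix_j}+\kappa(1-\sigma)\right]. \tag{18}$$
For $i=j$ and $x_i=x$, put $\varepsilon_x=(\eta_x,(H-E_N)\eta_x)/m$. Then
$$\frac tm\sum\eta_x^2\sum_{X'}\frac{D'}D\xi_i^2=Uc_x-\varepsilon_x-\mu b_x+\frac\kappa m\sum\eta_x^2(1-\sigma), \tag{19}$$
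and by (6),
$$\varepsilon_x\ge\max\{0,\ 2U(c_x-p_xb_x)\}. \tag{20}$$

On the left of (19), keep only the moves of particle $i$. For a move from $x$ to $y$ one has $D'/D=\eta_x/\eta_y$, and Hölder's inequality gives $\sum\eta_x^3/\eta_y\ge\|\eta_x\|^3/\|\eta_y\|$. On the right, (20) gives $Uc_x-\varepsilon_x\le U\min\{c_x,p_xb_x\}$. Division by $b_x$ proves (14).

Next multiply (18) by $f_{x_i}f_{x_j}/m^2$ and (19) by $f_x^2/m$, and sum over all labels and frozen positions. The contact terms of (18) add up to $U\sum_xf_x^2c_x$, because $\phi_i=\phi_j$ when $x_i=x_j$. Put $\alpha_i=f_{x_i}\phi_i^2/m$ and $P(X,X')=\sum_i\alpha_i\xi_i$. Using (20), we get
$$t\sum_X\sum_{X'}DD'P^2\le\sum_xf_x^2b_x(2Up-\mu)+\kappa\langle G_f^2(1-\sigma)\rangle. \tag{21}$$

Compare a move of particle $k$ with its reverse, for which we write $P'=P(X',X)$. Directly from the definitions,
$$P-P'=G_f'-G_f,\qquad -(P+P')=\alpha_k+\alpha_k'+\frac1m\sum_{i\ne k}f_{x_i}(\phi_i'-\phi_i)^2 .$$
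Hence $2(P^2+P'^2)\ge(G_f'-G_f)^2+(\alpha_k+\alpha_k')^2$. Twice the left side of (21) is therefore at least
$$\mathcal E_f+\frac tm\sum_{\text{links }xy}\sum_Y\frac{(f_x\eta_x^2+f_y\eta_y^2)^2}{\eta_x\eta_y}, \tag{22}$$
where
$$\mathcal E_f=tm\sum_{\text{links }xy}\sum_YD(x,Y)D(y,Y)\left[G_f(x,Y)-G_f(y,Y)\right]^2 .$$

To estimate the second term of (22), put $r=w_y/w_x$. Expanding the squares and using the arithmetic-geometric mean inequality, one finds
$$\frac{(f_x\eta_x^2+f_y\eta_y^2)^2}{\eta_x\eta_y}+\eta_x\eta_y\left(rf_x-\frac{f_y}r\right)^2\ge2rf_x^2\eta_x^2+\frac2rf_y^2\eta_y^2 .$$
Moreover $(\eta_x,\eta_y)\le mb/(w_xw_y)$. By (8), with $v=f/w$, the second term of (22) is at least
$$2t\sum_xf_x^2b_x\frac{(Aw)_x}{w_x}-tb\,(v,Kv).$$
We insert this in (21) and use (10) and $f_x^2b_x\le bv_x^2$. The result is our main estimate,
$$\mathcal E_f\le tb\,\big(v,(K+g)v\big)+2\kappa\langle G_f^2(1-\sigma)\rangle. \tag{23}$$
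It says that, for a widely spread $f$, the ratio $G_f$ changes little when a particle moves.

Inequality (16) follows from the case $f=\pi$. Then $(v,(K+g)v)=g/Z$. Jensen's inequality for the probability measure $G_\pi D^2$ gives $\langle G_\pi^2\sigma\rangle=\langle G_\pi^{5/2}\rangle\ge C^{3/2}$. Since $\mathcal E_\pi\ge0$,
$$C^{3/2}-C\le\tfrac12g\epsilon\,b .$$
If $\liminf C/b>0$, this implies $C\le1+o(1)$; otherwise (16) is trivial. On the other hand, Hölder's inequality gives
$$1=\sum_Y\psi^2\le\Big(\sum_Y\psi(Y)D(x,Y)\Big)^{2/3}\|\eta_x\|^{2/3},$$
so that $(D,a_x^\dagger\psi)\ge b_x^{-1/2}\ge w_x/\sqrt b$. Since $\|D\|\le1$,
$$N_0+1=\frac1Z\Big\|\sum_xw_xa_x^\dagger\psi\Big\|^2\ge\frac Zb .$$
As $Z\to\infty$, this proves (16).

For (15), let $h_x=\langle G_xG_f\rangle$. By (12) and the Schwarz inequality,
$$(h_x-h_y)^2\le(\eta_x,\eta_y)\sum_YD(x,Y)D(y,Y)\left[G_f(x,Y)-G_f(y,Y)\right]^2 .$$
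Multiply by $w_xw_y$, sum over links and use (23):
$$(wh,K\,wh)\le\frac bt\,\mathcal E_f\le b^2\big(v,(K+g)v\big)+\frac{2\kappa b}{t}\langle G_f^2\rangle. \tag{24}$$

We now deform $f$ from $\delta_x$ to $\pi$, using as generator the Bogoliubov-type frequency
$$\omega=\sqrt{K(K+g)}=K+\frac1\pi\int_0^g\sqrt{\frac{g-r}{r}}\,\Big(1-\frac r{K+r}\Big)\,dr ,$$
where the prefactor contains the number $\pi$. The matrix $(K+r)^{-1}$ has nonnegative entries. Hence $\omega$ has nonpositive off-diagonal entries, and $e^{-\beta\omega}$ preserves positivity. Put $v_\beta=e^{-\beta\omega}\delta_x/w_x$ and $f_\beta=wv_\beta$. Since $\omega w=0$, each $f_\beta$ is a probability distribution. The function $F(\beta)=\langle G_{f_\beta}^2\rangle$ has $F(0)=b_x+c_x$ and $F(\infty)=C$. Let $F^*$ be its supremum.

With $\omega_j=\sqrt{\lambda_j(\lambda_j+g)}$, define
$$Q(\beta)=\frac1{w_x^2}\sum_j(\lambda_j+g)e^{-2\beta\omega_j}u_j(x)^2=\big(v_\beta,(K+g)v_\beta\big)-\frac gZ .$$
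The Schwarz inequality and (24) give
$$-F'=2(\omega v_\beta,wh)\le2\sqrt Q\,(wh,K\,wh)^{1/2}\le2bQ+2\sqrt Q\left(\frac{b^2g}{Z}+\frac{2\kappa bF^*}{t}\right)^{1/2}. \tag{25}$$
By (9),
$$2\int_0^\infty Q\,d\beta=\frac1{w_x^2}\sum_j\sqrt{1+\frac g{\lambda_j}}\;u_j(x)^2\le\frac{1+J\sqrt g}{w_x^2}.$$
The same bound holds for $\int_0^\infty e^{\beta\omega_1}Q\,d\beta$, because $2\omega_j-\omega_1\ge\omega_j$. Another use of the Schwarz inequality, with $\omega_1\ge\sqrt{g\lambda_1}$, shows that $\int_0^\infty\sqrt Q\,d\beta\le\text{const}\,\lambda_1^{-1/4}/w_x$. Integrating (25) from any $\beta$ to infinity, we obtain
$$F^*\le C+\frac b{w_x^2}(1+J\sqrt g)+\frac{\text{const}}{w_x}\left(g\epsilon^2b^2+2\epsilon bF^*\right)^{1/2},$$
with a constant depending only on $g$ and $J$. For $w_x$ bounded below, the last term is $o(1)(b+F^*)$. Solving for $F^*\ge F(0)$ proves (15) and completes the criterion.

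To prove (A), take $w=1$, so that $Z=|\Lambda|$ and $J=I$. Since $\sum_xn_x^2\ge m^2/|\Lambda|$, the bounds (7) give
$$\rho-1-\Delta\le\frac{\mu+tz_-}{U}\le\rho .$$
Evaluating (5) at the maximum of $s$ shows that we may take $p_x=p=\rho+\Delta+3$. We may assume that the right side of (3) is positive, and then (10) holds.

At a site where $b_x=b$, the left side of (14) is at least $tz_-$. Hence $c_x\ge b(\rho-1-\Delta-o(1))$. At the same site, (15) gives $c_x\le C+bI\sqrt g+o(1)(b+C)$. Therefore $\liminf C/b\ge\rho-1-\Delta-I\sqrt g$, and (16) yields (3).

We turn to the comb and to (B), beginning with the one-particle problem. Let $\Pi$ project on the site $y=0$ of a finger, and let $T$ be the adjacency matrix of the finger plus $z\Pi$. Its largest eigenvalue $\tau$ lies in $[z,z+2]$. By rank-one interlacing, the others are at most $2$. Let $w_y$ be the positive normalized eigenvector for $\tau$, and take $w_{(x,y)}=w_y$. With $K_\Gamma$ the Laplacian of the backbone,
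$$Aw=\tau w,\qquad Z=|\Gamma|,\qquad K=K_\Gamma\otimes\Pi+1\otimes(\tau-T).$$

Suppose that a nonnegative function on a finger satisfies $s_{y-1}+s_{y+1}\ge\frac52s_y$ for $1\le|y|\le L$, with $s_{\pm(L+1)}=0$. Induction from the tips shows that $s_y\le2^{-|y|}s_0$. This applies to $w$, since $\tau\ge3$. The eigenvalue equation also shows that neighbouring values of $w$ have ratio at most $\tau$. Thus, uniformly in $L$,
$$(z+2)^{-|y|}\le\frac{w_y}{w_0}\le2^{-|y|},\qquad w_0^2\ge\frac35,\qquad q\equiv\sum_yw_y^4\ge\frac9{25}. \tag{26}$$
Now $\tau-T\ge1-ww^{\mathsf T}$ and $\|\Pi-ww^{\mathsf T}\|=\sqrt{1-w_0^2}<2/3$. Therefore, for $\lambda\ge0$,
$$\lambda\Pi+\tau-T\ge\tfrac13\min\{\lambda,1\}. \tag{27}$$
Decomposing $K$ along the eigenvectors of $K_\Gamma$, we conclude that the comb satisfies (9) with $J=2(I+1)$.

Write $\mu=-t\tau+U\nu$. By (7), $0\le\nu\le\rho$. Assume from now on that $U(\rho+3)\le t/2$. Given a solution of (5), let $\bar s_y$ be its maximum over the backbone coordinate. Then
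$$U\bar s_y^3\le t\big((T-\tau)\bar s\big)_y+U(\rho+3)\bar s_y .$$
In particular $T\bar s\ge\frac52\bar s$, so $\bar s_y\le2^{-|y|}\bar s_0$. Taking the scalar product with $w$ gives $w_0\bar s_0^3\le\frac53(\rho+3)w_0\bar s_0$. At height $y$ we may therefore choose
$$p_y=2(\rho+3)\,4^{-|y|}. \tag{28}$$
Thus (10) holds, and $g=8U(\rho+3)/t$.

We also need a sharp lower bound on $\nu$, which follows by localization into blocks, as in Ref. [19]. For a fixed integer $\ell$, divide $\Gamma$ into connected pieces containing between $\ell$ and $(z+1)\ell$ sites. To do so, repeatedly cut from a rooted spanning tree a minimal branch with at least $\ell$ sites, and join the final remainder to the last branch. Dropping from (8) the links between pieces lowers $K$ and leaves independent small combs. By (27), each has a one-particle gap bounded below in terms of $\ell$ and $z$ only.

Consider such a comb with $M$ backbone sites. Let $e(n)$ be its $n$-particle ground-state energy, with one-body operator $tK$ and repulsion $2U$. For bounded $n$, first-order perturbation theory gives
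$$e(n)=Uq\,\frac{n(n-1)}M+O_\ell(U^2).$$
The error is uniform in $L$, because the gap is uniform and the perturbation has norm at most $Un^2$. By convexity, $e$ lies above the line through its values at $\lfloor\rho M\rfloor$ and $\lfloor\rho M\rfloor+1$. Hence, for all $n$,
$$e(n)\ge Uq\left[2(\rho-1/\ell)n-\rho(\rho+1/\ell)M\right]-O_\ell(U^2)(n+M).$$
Summing over the pieces, and using (7) and $\rho|\Gamma|\le m$, gives $\nu\ge q(\rho-3/\ell)-O_\ell(U)$.

Let $\delta$ denote any quantity that vanishes in the iterated limit of (4). Since $\ell$ is arbitrary,
$$\nu\ge q\rho-\delta. \tag{29}$$

We can now apply the criterion. At each height $y$, choose the site where $b_{(x,y)}$ is largest. Write this value as $r_y^2/w_y^2$, so that $b=\max_yr_y^2$. Let $\theta_y$ be the minimum appearing in (14) at the chosen site. Using $Tw=\tau w$, we get from (14)
$$t\sum_{y'=y\pm1}\frac{w_{y'}}{w_y}\left(\frac{r_y}{r_{y'}}-1\right)\le U(\theta_y-\nu)+\kappa, \tag{30}$$
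where terms beyond the tips are omitted. Multiplying by $w_y^2$ and summing gives
$$t\sum_yw_yw_{y+1}\frac{(r_y-r_{y+1})^2}{r_yr_{y+1}}\le U\Big(\sum_yw_y^2\theta_y-\nu\Big)+\kappa. \tag{31}$$

At a height where $r_y$ is maximal, the left side of (30) is nonnegative. There $p_y\ge\nu-\kappa/U\ge\rho/4$, for small $U$ and large arrays. By (28), this height satisfies $|y|\le R_0$, with $R_0$ depending only on $\rho$.

Fix $R\ge R_0$. The right side of (31) is at most $2U(\rho+3)+\kappa$. By (26), neighbouring values of $r_y$ with $|y|\le R$ therefore have ratio $1+\delta$. Hence $r_y^2\ge(1-\delta)b$ on this whole range. Dividing (15) by $r_y^2/w_y^2$ at the chosen sites, and recalling that $g=O(U)$, we find
$$\theta_y\le\frac Cb\,w_y^2+\delta\left(1+\frac Cb\right)\qquad(|y|\le R).$$
For $|y|>R$ we use $\theta_y\le p_y$. Since the left side of (31) is nonnegative, (29) yields
$$q\rho-\delta\le\sum_yw_y^2\theta_y\le q\,\frac Cb+\delta\left(1+\frac Cb\right)+2(\rho+3)\,4^{-R}.$$
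Take the iterated limit and then let $R\to\infty$. As $q\ge9/25$, this gives $\liminf_{U\to0}\liminf C/b\ge\rho$. Together with (16) and $N_0\le N\le\rho Z$, it proves (4).

In summary, the Bose-Hubbard ground state has a true condensate at large filling on every array of dimension $d>1$, trees included. On combs over a backbone of constant coordination and dimension $d>1$, it has one at any density per backbone site for weak repulsion. In the limit (4), the fraction of particles at height $y$ approaches $w_y^2$. The state is thus coherent along the whole backbone and exponentially confined across it by the connectivity alone, as found in Ref. [1] without interactions. The finger length can diverge as slowly as one wishes, so this happens on arrays whose overall dimension is below two.

Our results concern zero temperature and on-site repulsion. On the fractals above no order is expected at positive temperature, as is known for spin models with continuous symmetry [20]. In (B) the particle number scales with the backbone, because a diverging backbone density would cost a diverging interaction energy per particle.

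Two limiting cases remain outside the argument. The first is $d=1$, which includes the ring backbone of Ref. [1]. There the sum in (9) diverges logarithmically, in agreement with the absence of ground-state BEC in one-dimensional fluids of finite compressibility [21]. The second is the hard-core limit studied in Ref. [10]. Since (A) and (B) give true long-range order on the gasket at finite $U$, any algebraic decay that persists at $U=\infty$ must be an effect of strong coupling and is not imposed by the fractal geometry.

---

[1] R. Burioni, D. Cassi, I. Meccoli, M. Rasetti, S. Regina, P. Sodano and A. Vezzani, *Bose-Einstein condensation in inhomogeneous Josephson arrays*, cond-mat/0004100.

[2] R. Burioni, D. Cassi, M. Rasetti, P. Sodano and A. Vezzani, J. Phys. B **34**, 4697 (2001).

[3] P. Buonsante, R. Burioni, D. Cassi and A. Vezzani, Phys. Rev. B **66**, 094207 (2002).

[4] F. Fidaleo, D. Guido and T. Isola, arXiv:0812.0274; F. Fidaleo, arXiv:2104.02515.

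[5] P. Buonsante, R. Burioni, D. Cassi, V. Penna and A. Vezzani, Phys. Rev. B **70**, 224510 (2004).

[6] *Quantum phases and transitions of bosons on a comb lattice*, arXiv:2412.06915.

[7] K. Dutkiewicz, M. Płodzień, A. Rojo-Francàs, B. Juliá-Díaz, M. Lewenstein and T. Grass, arXiv:2505.16885.

[8] N. Bray-Ali, J. E. Moore, T. Senthil and A. Vishwanath, cond-mat/0507587.

[9] O. Evnin, arXiv:2512.09480.

[10] R. Canyellas, J. van Poppelen, A. M. Black-Schaffer, M. I. Katsnelson and A. A. Bagrov, arXiv:2611.23065.

[11] T. Kennedy, E. H. Lieb and B. S. Shastry, Phys. Rev. Lett. **61**, 2582 (1988).

[12] M. Aizenman, E. H. Lieb, R. Seiringer, J. P. Solovej and J. Yngvason, Phys. Rev. A **70**, 023612 (2004).

[13] OpenAI, *Ground-state condensation in the dilute hard-sphere gas* and *Bose-Einstein condensation at positive temperature in the dilute hard-sphere gas*, preprints (2026), github.com/openai/math.

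[14] C. Garban and T. Spencer, J. Math. Phys. **63**, 093302 (2022).

[15] E. H. Lieb and A. D. Sokal, Commun. Math. Phys. **80**, 153 (1981).

[16] J. Borcea, P. Brändén and T. M. Liggett, J. Amer. Math. Soc. **22**, 521 (2009); J. Borcea and P. Brändén, Invent. Math. **177**, 541 (2009). The Gaussian multiplier goes back to Laguerre.

[17] M. Hoffmann-Ostenhof and T. Hoffmann-Ostenhof, Phys. Rev. A **16**, 1782 (1977).

[18] M. Barlow, T. Coulhon and A. Grigor'yan, Invent. Math. **144**, 609 (2001).

[19] E. H. Lieb and J. Yngvason, Phys. Rev. Lett. **80**, 2504 (1998).

[20] D. Cassi, Phys. Rev. Lett. **68**, 3631 (1992).

[21] L. Pitaevskii and S. Stringari, J. Low Temp. Phys. **85**, 377 (1991).
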